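\documentclass[11pt]{article}
\usepackage{times,amsmath,amsfonts,amsthm,amssymb}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\begin{center}
{\Large\bf Minimax rates and adaptation in arbitrary linear inverse problems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A signal is observed through an arbitrary bounded linear operator $K$ in Gaussian white noise. We show that the minimax risk over a Besov body with $1<p,q<\infty$, in $L_r$ loss with $1\le r<\infty$, is equivalent to a subgaussian modulus of continuity: the largest second moment of a prior on the body whose image under $K$ is subgaussian at the noise level. The constants depend only on $p,q,r$, so no logarithmic factor is lost. The equivalence extends to the unit ball of any UMD space. It fails for $\ell_1$ and $\ell_\infty$ balls and for sup-norm loss. It implies that a convex program is rate optimal and that statistical estimation is equivalent to optimal recovery. It also yields a necessary and sufficient condition for exact rate adaptation along a nested scale of classes.
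\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is the accuracy with which a signal $\theta$, known to lie in a class $\Theta$, can be recovered from
\begin{equation}\label{eq:model}
Y=K\theta+\epsilon Z .
\end{equation}
Here $K$ is a linear operator into a Hilbert space and $Z$ is Gaussian white noise. The target is a linear image $B\theta$, for example the function whose wavelet coefficients are $\theta$. The benchmark is the minimax risk
\[
R_N(\Theta,\epsilon)=\inf_{T}\sup_{\theta\in\Theta}\E_\theta\|T(Y)-B\theta\|^2 .
\]

Suppose first that $K$ has a wavelet-vaguelette decomposition (WVD) in the sense of \citet{Donoho95}, and that $\Theta$ is a Besov body. Then the operator, the class and the loss are all described by one system of resolution levels. For squared error, \citet{JP13} found the exact order of $R_N$ in a ``dense'', a ``sparse'' and a ``critical'' regime, and attained it with one estimator. In the critical regime the risk can accumulate over logarithmically many levels, so that no single level determines the rate. For a general operator there are no common levels at all.

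Our aim is to determine the exact order of $R_N$ with no structural assumption on $K$. The answer is given by the \emph{subgaussian modulus of continuity}
\begin{equation}\label{eq:Omega}
\Omega(\Theta,\epsilon)^2=\sup\Big\{\E\|BX\|^2:\ X\in\Theta\ \text{a.s.},\ \
\E e^{\langle v,KX\rangle}\le e^{\epsilon^2|v|^2/2}\ \text{for all }v\Big\}.
\end{equation}
This is a linear program in the law of $X$, and involves no estimator, likelihood or posterior. Our main result, Theorem \ref{thm:main}, states that
\begin{equation}\label{eq:informal}
c\,\Omega(\Theta,\epsilon)^2\le R_N(\Theta,\epsilon)\le4\,\Omega(\Theta,\epsilon)^2
\end{equation}
for every Besov body $\Theta^\alpha_{p,q}(C)$ with $1<p,q<\infty$, every $L_r$ loss with $1\le r<\infty$, every $K$ and every $\epsilon>0$. The constant $c>0$ depends only on $p,q,r$. Theorem \ref{thm:adapt} then identifies, again for every $K$, the rates that one estimator can attain simultaneously along a nested scale. Theorem \ref{thm:sharp} shows that convexity of $\Theta$ is not enough for (\ref{eq:informal}). Among $\ell_p$ balls and $\ell_r$ losses, it holds with a constant free of $K$, $B$ and the dimensions exactly when $1<p<\infty$ and $r<\infty$.

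Earlier descriptions of $R_N$ up to constants are of three kinds. For a linear functional, the risk over a convex class is governed by the ordinary modulus of continuity, and hence by optimal recovery \citep{DL91,Donoho94}. For direct observations with Hilbert loss it is governed by local entropy \citep{Birge83,YB99,Neykov}. For diagonal and nearly diagonal problems it can be computed one coordinate at a time \citep{Pinsker80,DJ98,Donoho95,JR04,JP13}; see \citet{Cavalier08} for a survey. The closest work on arbitrary operators is that of Juditsky and Nemirovski. They showed that linear estimators are minimax up to logarithmic factors for a family of problems which includes $\ell_p$ balls with $p\ge2$ and $\ell_r$ losses with $r\le2$ \citep{JN18a,JN18b}. Their polyhedral estimators apply to all convex classes, and are shown to be nearly optimal in that family and in some diagonal cases \citep{JN20}; see also \citet{JN26} for upper bounds under sparsity. We know of no earlier characterization up to constants for arbitrary $K$, even for an $\ell_p$ ball with $p<2$ and Euclidean loss.

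The difficulty lies in the lower bound. A prior allowed in (\ref{eq:Omega}) may be easy to estimate, because a component of large entropy can be detected without being estimated, and can thereby reveal the other components. We build resolution levels from the prior itself, by a sequence of entropy-penalized partitions. We then resample the martingale increments between levels independently, and show that the data carry little information about the resulting sum. The unconditionality of martingale differences (UMD) ensures that the resampled prior stays, with high probability, in a fixed multiple of $\Theta$.

Several ingredients are borrowed. The partitions are the entropy-constrained quantizers of \citet{CLG89}. Decompositions of a measure into well concentrated pieces at a small cost in entropy appear in \citet{Austin18} and \citet{Eldan20}. The resampling is the decoupled tangent sequence of \citet{KW92}, and its link with UMD is due to Hitczenko and to \citet{McConnell89}. Rate-distortion and posterior sampling arguments were used by \citet{Liu25} and \citet{Zadik26} to prove the majorizing measure theorem. Our estimator is a smooth, weighted relative of the polyhedral estimator. We obtain it by dualizing a lower bound, as \citet{PW19} do for functionals.

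\textbf{Outline of the paper.} \
Section \ref{sec:estimator} fixes the setting and describes the estimator. The three theorems are stated in Section \ref{sec:main}. Upper bounds are proved in Section \ref{sec:upper} and lower bounds in Section \ref{sec:lower}, whose Lemma \ref{lem:key} is the central step. The extra argument needed for $L_1$ loss and the counterexamples are in the Supplementary Material (SM).

\section{The subgaussian modulus and a convex estimator}\label{sec:estimator}

Throughout, $\Theta$ is the closed unit ball of a separable reflexive real Banach space $E$. The operator $K$ is bounded from $E$ into a separable Hilbert space $\cH$. The operator $B$ is compact from $E$ into a separable Banach space $(F,\|\cdot\|)$. Hilbert norms are written $|\cdot|$. Model (\ref{eq:model}) means that we observe $Y(v)=\langle K\theta,v\rangle+\epsilon Z(v)$ for $v\in\cH$, where $Z(v)\sim N(0,|v|^2)$ is linear in $v$. Correlated noise is covered by whitening. In the weak topology $\Theta$ is compact and metrizable, and both $B\theta$ and $\langle K\theta,v\rangle$ are continuous on it.

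A random vector $W$ in a Hilbert space is \emph{$\sigma$-subgaussian} if $\E e^{\langle v,W\rangle}\le e^{\sigma^2|v|^2/2}$ for all $v$. Such a vector is centered. For any probability $\mathbb Q$, the variational formula for relative entropy gives $\langle v,\E_{\mathbb Q}W\rangle\le \mathrm{KL}(\mathbb Q\,\|\,\PP)+\sigma^2|v|^2/2$. Optimizing in $v$ gives the known bounds \citep[cf.][]{RZ16}
\begin{equation}\label{eq:transport}
\big|\E[W\mid A]\big|^2\le2\sigma^2\log\frac1{\PP(A)},\qquad
\E\big|\E[W\mid V]\big|^2\le2\sigma^2I(W;V),
\end{equation}
for events $A$ and random variables $V$, where $I$ is mutual information.

Call $X$ \emph{feasible} if $X\in\Theta$ a.s.\ and $KX$ is $\epsilon$-subgaussian. Feasibility is preserved by conditional expectation and by multiplication with an independent random sign. Since $B\Theta$ is compact, conditioning on a finite partition gives, for each $\delta>0$, a feasible $X'$ with finitely many values and
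\begin{equation}\label{eq:finite}
\|BX-BX'\|\le\delta\quad\text{a.s.}
\end{equation}
The ordinary modulus of continuity is
\[
\omega(\Theta,\delta)=\sup\{\|B\theta\|:\theta\in\Theta,\ |K\theta|\le\delta\}.
\]
It satisfies $\omega(\Theta,s\delta)\le s\,\omega(\Theta,\delta)$ for $s\ge1$. Taking $X=\pm\theta$ shows that $\omega(\Theta,\epsilon)\le\Omega(\Theta,\epsilon)$. We write $\omega(\delta)$ and $\Omega$ when the class is understood.

A \emph{contrast} is a finite sum
\begin{equation}\label{eq:contrast}
g(y)=\sum_iw_i\big[\cosh\big(y(v_i)/\epsilon\big)-e^{|v_i|^2/2}\big],\qquad w_i\ge0,\quad v_i\in\cH ,
\end{equation}
where $y(v)=\langle y,v\rangle$ if $y\in\cH$. It is even and convex in $y$. The associated estimator is any measurable choice of
\begin{equation}\label{eq:estimator}
\widehat\theta_g\in\arg\min_{\theta\in\Theta}g(Y-K\theta).
\end{equation}
The contrast will be a nearly optimal solution of the program dual to (\ref{eq:Omega}).

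There is also a deterministic problem to compare with. Let $\mathcal A$ consist of the sets $A=\{y:(y(v_1),\dots,y(v_n))\in A_0\}$, where the $v_i$ are orthonormal and $A_0\subset\R^n$ is closed, symmetric and convex, with standard Gaussian measure at least $1/2$. Put
\begin{equation}\label{eq:Delta}
\Delta(\Theta,\epsilon)=\inf_{A\in\mathcal A}\ \sup\{\|B\theta\|:\theta\in\Theta,\ K\theta\in\epsilon A\}.
\end{equation}
Within a factor $2$, the supremum is the error of optimal recovery when an adversary chooses the noise in $\epsilon A$.

\section{Besov bodies and the minimax bounds}\label{sec:main}

The UMD constant $u(E)$ is the least $u$ such that
\[
\E\Big\|\sum_j\pm d_j\Big\|_E^2\le u^2\,\E\Big\|\sum_jd_j\Big\|_E^2
\]
for all finite martingale difference sequences in $E$ and all fixed signs. The space is UMD if $u(E)<\infty$. The standard facts that we use are in \citet[Chapters 4 and 7]{HNVW}. In particular, UMD spaces are reflexive, and the inequality extends to every moment $1<s<\infty$ with a constant depending only on $s$ and $u(E)$. The Besov body
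\[
\Theta^\alpha_{p,q}(C)=\Big\{\theta:\ \sum_{j\ge0}2^{(\alpha+1/2-1/p)qj}\|\theta_j\|_p^q\le C^q\Big\},\qquad\theta_j\in\R^{2^j},
\]
is the unit ball of a space isometric to a subspace of $\ell_q(\ell_p)$. For $1<p,q<\infty$ its UMD constant is therefore bounded in terms of $p$ and $q$ alone. Sobolev and Schatten balls with $1<p<\infty$ are further examples.

We make one of the following assumptions on the loss.
\begin{itemize}
\item[(L1)] $F$ is a closed real subspace of a complex interpolation space $[F_0,F_1]_\tau$, where $0<\tau<1$, $F_0$ is a Hilbert space and $F_1$ is UMD.
\item[(L2)] $F=L_1(\nu)$ for some measure $\nu$.
\end{itemize}
Condition (L1) covers $L_r$ for $1<r<\infty$, with $F_0=L_2$ and $F_1=L_{r_1}$ for a suitable $r_1\in(1,\infty)$. It also covers Sobolev, Besov and Schatten norms with indices in $(1,\infty)$.

\begin{theorem}\label{thm:main}
Let $E$ be UMD and let $F$ satisfy {\rm(L1)} or {\rm(L2)}. There is $c>0$, depending only on $u(E)$ and, under {\rm(L1)}, on $\tau$ and $u(F_1)$, such that for all $K$, $B$ and $\epsilon>0$,
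\begin{equation}\label{eq:main}
c\,\Omega(\Theta,\epsilon)^2\le R_N(\Theta,\epsilon)\le4\,\Omega(\Theta,\epsilon)^2
\end{equation}
and
\begin{equation}\label{eq:recovery}
c\,\Omega(\Theta,\epsilon)^2\le\Delta(\Theta,\epsilon)^2\le2\,\Omega(\Theta,\epsilon)^2 .
\end{equation}
Moreover, for each $\delta>0$ there is a contrast $g$ for which $B\widehat\theta_g$ has maximum risk at most $4\Omega(\Theta,\epsilon)^2+\delta$. This bound remains valid when $Z$ is any random linear functional with $\E e^{Z(v)}\le e^{|v|^2/2}$ for all $v$.
\end{theorem}

To obtain (\ref{eq:informal}), let $B$ be wavelet synthesis into $L_r[0,1]$, which is compact when $\alpha>(1/p-1/r)_+$. The last assertion of the theorem shows that Gaussian noise is least favorable, up to a constant, among all subgaussian noises. The relation $R_N\asymp\Delta^2$ carries the principle of \citet{Donoho94}, that estimation is equivalent to optimal recovery, from linear functionals to global losses.

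Next consider adaptation. Let $\Gamma\subset\R$ be compact, and let $(\Theta_\gamma)_{\gamma\in\Gamma}$ be an increasing family of unit balls of spaces $E_\gamma$, with $K$ and $B$ defined on the largest. The main example is $\Theta^\alpha_{p,q}(C)$ with $\gamma=-\alpha$.

\begin{theorem}\label{thm:adapt}
Suppose that $\sup_\gamma u(E_\gamma)\le u<\infty$ and that $F$ satisfies {\rm(L1)} or {\rm(L2)}. Let $\psi:\Gamma\to(0,\infty)$ be continuous and nondecreasing, with minimum $\psi_*$, and put $\epsilon_\gamma=\epsilon\sqrt{1+\log(\psi_\gamma/\psi_*)}$. Then
\begin{equation}\label{eq:adapt}
\inf_T\ \sup_{\gamma\in\Gamma}\ \sup_{\theta\in\Theta_\gamma}\frac{\E_\theta\|T-B\theta\|^2}{\psi_\gamma^2}
\ \asymp\
\sup_{\gamma\in\Gamma}\frac{\Omega(\Theta_\gamma,\epsilon)^2+\omega(\Theta_\gamma,\epsilon_\gamma)^2}{\psi_\gamma^2},
\end{equation}
with constants depending only on $u$ and, under {\rm(L1)}, on $\tau$ and $u(F_1)$.
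\end{theorem}

Thus, when $\psi_\gamma^2$ is the minimax rate, exact rate adaptation is possible if and only if $\omega(\Theta_\gamma,\epsilon_\gamma)\lesssim\psi_\gamma$ uniformly in $\gamma$. The two-point obstruction known for linear functionals \citep{Lepski90,BL96,CL05} is the only one, whatever the operator. For finite unions of convex sets, \citet{JN22} give adaptive procedures at the cost of a logarithmic increase in sample size.

\begin{remark}
Take squared error and a WVD with ill-posedness index $\beta>0$. With $a=\alpha-(1/p-1/2)_+$ and $C$ fixed,
\[
\omega(\delta)^2\lesssim\sum_j\min(2^{-2aj},2^{2\beta j}\delta^2)\lesssim\delta^{2a/(a+\beta)} .
\]
At $\delta^2=\epsilon^2\log\epsilon^{-1}$ this is at most the rate of \citet{JP13} in each of their regimes, which explains why adaptation to $\alpha$ is free there.

The criterion can also fail. Consider periodic convolution with a boxcar of badly approximable width. Its Fourier multiplier is $O(k^{-2})$ at the continued fraction denominators $k$, whose successive ratios are bounded. The functions $k^{-\alpha}\cos2\pi kt$ then give $\omega(\delta)^2\gtrsim\delta^{2\alpha/(\alpha+2)}$. For $p=q=2$ the minimax rate is $\epsilon^{2\alpha/(\alpha+2)}$ \citep{JR04}. Hence no estimator attains it for two values of $\alpha$.
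\end{remark}

\begin{theorem}\label{thm:sharp}
For $p,r\in[1,\infty]$, let $c(p,r)$ be the infimum of $R_N/\Omega^2$ over all problems with $E=\ell_p^n$, $F=\ell_r^m$ and $\Omega>0$, the dimensions and the matrices $K,B$ being arbitrary. Then $c(p,r)>0$ if and only if $1<p<\infty$ and $r<\infty$.
\end{theorem}

\begin{remark}
For operators with a WVD, \citet{JP13} also treat nonconvex bodies and adapt to $p$, $q$ and $C$. We do not address these questions for general $K$. Nor do we claim that a good contrast can be computed in polynomial time.
\end{remark}

\section{Upper bound on the risk}\label{sec:upper}

This section uses neither the UMD property nor (L1)--(L2), and all constants in it are absolute.

\textbf{Duality.} \
The following bound, with $\phi(\theta)=\|B\theta\|^2$, gives the upper bound in (\ref{eq:main}) and the last assertions of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:dual}
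Let $\phi$ be even and weakly continuous on $\Theta$, and let $\Phi=\sup\E\phi(X)$ over feasible $X$. For each $\delta>0$ there is a contrast $g$ such that
\begin{equation}\label{eq:certificate}
\phi(\theta)\le\Phi+\delta+g(K\theta),\qquad\theta\in\Theta .
\end{equation}
If $\E e^{Z(v)}\le e^{|v|^2/2}$ for all $v$, then $\E_\theta\,\phi\big((\widehat\theta_g-\theta)/2\big)\le\Phi+\delta$ for all $\theta\in\Theta$.
\end{proposition}

\begin{proof}
The probability measures $\mu$ on $\Theta$ form a compact convex set, and the contrasts form a convex cone. The function $L(\mu,g)=\int[\phi(\theta)-g(K\theta)]\,d\mu$ is affine in each argument and continuous in $\mu$. By the minimax theorem of \citet{Fan53}, $\inf_g\sup_\mu L=\sup_\mu\inf_gL$. Now $\inf_gL(\mu,g)$ equals $\int\phi\,d\mu$ if the symmetrization of $\mu$ is feasible, and $-\infty$ otherwise. So the common value is $\Phi$, which proves (\ref{eq:certificate}).

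The point $x=(\widehat\theta_g-\theta)/2$ lies in $\Theta$, and $2Kx=\epsilon Z-(Y-K\widehat\theta_g)$. As $g$ is even and convex, (\ref{eq:estimator}) gives
\begin{equation}\label{eq:basic}
g(Kx)\le\tfrac12g(\epsilon Z)+\tfrac12g(Y-K\widehat\theta_g)\le g(\epsilon Z).
\end{equation}
Apply (\ref{eq:certificate}) at $x$ and use $\E g(\epsilon Z)\le0$.
\end{proof}

\textbf{Optimal recovery.} \
Take $\phi=\|B\theta\|^2$ and put $G=g+\Omega^2+\delta$. By (\ref{eq:certificate}) at $\theta=0$, we have $G\ge G(0)\ge0$. For Gaussian noise $\E G(\epsilon Z)=\Omega^2+\delta$. By Markov's inequality, $A=\{y:G(\epsilon y)\le2(\Omega^2+\delta)\}$ belongs to $\mathcal A$. Then (\ref{eq:certificate}) gives $\Delta^2\le2\Omega^2$ on letting $\delta\to0$.

Conversely, let $N$ be the gauge of any $A\in\mathcal A$, and let $\widehat\theta$ minimize $N(Y-K\theta)$ over $\Theta$. As in (\ref{eq:basic}), $x=(\widehat\theta-\theta)/2$ satisfies $N(Kx)\le\epsilon N(Z)$. So $x/\max(1,N(Z))$ is allowed in the supremum in (\ref{eq:Delta}). The Gaussian seminorm $N(Z)$ has median at most $1$, and hence second moment bounded by an absolute constant \citep[Section 3.1]{LT91}. Thus $R_N\lesssim\Delta^2$, and (\ref{eq:recovery}) will follow from (\ref{eq:main}).

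\textbf{Entropy-penalized partitions.} \
Let $h$ be a Hilbert space valued function on a finite probability space with no null points. Write $h_A=\E[h\mid A]$. For a partition $\cP$ with Shannon entropy $H(\cP)$, and for $\lambda>0$, put
\[
\Psi_\lambda(\cP)=\E\big|\E[h\mid\cP]\big|^2-\lambda H(\cP).
\]

\begin{lemma}\label{lem:partition}
There is an absolute constant $\kappa\ge1$ with the following property. If no refinement of $\cP$ increases $\Psi_\lambda$, then $h-h_A$ is $\sqrt{\kappa\lambda}$-subgaussian conditionally on each cell $A\in\cP$.
\end{lemma}

\begin{proof}
Fix a unit vector $v$ and $t>0$. Let $A'$ be the part of $A$ on which $\langle v,h-h_A\rangle\ge t$, and suppose that $\pi=\PP(A'\mid A)>0$. Splitting $A'$ from $A$ increases the first term of $\Psi_\lambda$ by at least $\PP(A)\pi|h_{A'}-h_A|^2\ge\PP(A)\pi t^2$. It increases the entropy by
\[
\PP(A)\big[-\pi\log\pi-(1-\pi)\log(1-\pi)\big]\le\PP(A)\,\pi\log(e/\pi).
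\]
Therefore $\pi\le e^{1-t^2/\lambda}$. The same holds for $-v$. A centered variable with these tails has the stated moment generating function bound.
\end{proof}

A first consequence is that the tails of a feasible vector are controlled by the ordinary modulus.

\begin{lemma}\label{lem:tail}
There is an absolute constant $c_0$ such that, for every feasible $X$ and $t>0$,
\[
\PP\big\{\|BX\|>c_0\big(\Omega+\omega(\epsilon\sqrt t)\big)\big\}\le e^{-t}.
\]
In particular $\E\|BX\|^4\lesssim\Omega^4$.
\end{lemma}

\begin{proof}
By (\ref{eq:finite}) we may work on a finite probability space. Let $W=KX/\epsilon$. Take an event of probability at least $e^{-t}$, and let $\PP',\E'$ denote conditioning on it. Under $\PP'$, let $\cP$ maximize $\Psi_4$ for $h=W$. Put $\bar X=\E'[X\mid\cP]$ and $V=\E'|K\bar X/\epsilon|^2$.

The first bound in (\ref{eq:transport}) gives $V\le2t+2H(\cP)$. Comparison with the trivial partition gives $4H(\cP)\le V$. Hence $V\le4t$, and
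\[
\E'\|B\bar X\|\le\omega(\epsilon\sqrt t)\ \E'\max\Big(1,\frac{|K\bar X|}{\epsilon\sqrt t}\Big)\le3\,\omega(\epsilon\sqrt t).
\]
By Lemma \ref{lem:partition}, $(X-\bar X)/(2\sqrt\kappa)$ is feasible under $\PP'$. So $\E'\|BX\|\le2\sqrt\kappa\,\Omega+3\,\omega(\epsilon\sqrt t)$. The event that $\|BX\|$ exceeds this value must therefore have probability less than $e^{-t}$. The moment bound follows because $\omega(\epsilon\sqrt t)\le\sqrt t\,\Omega$ for $t\ge1$.
\end{proof}

\textbf{The adaptive upper bound.} \
Both sides of (\ref{eq:adapt}) scale in the same way when $\psi$ is multiplied by a constant. So assume that the right side is at most $1$. Let $\rho_k=2^k\psi_*$, where $k$ runs from $0$ to the first index with $\rho_k\ge\max\psi$. Let $\Theta^k$ be the largest $\Theta_\gamma$ with $\psi_\gamma\le\rho_k$, and put $x=\psi_\gamma/\psi_*\in[1,2^k]$. Then $\Omega(\Theta^k,\epsilon)\le\rho_k$. Since $x/\sqrt{1+\log x}$ is increasing,
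\[
\omega(\Theta^k,\epsilon\sqrt{k+1})\le\psi_*\,x\sqrt{\frac{k+1}{1+\log x}}\le2\rho_k .
\]
If $X$ is feasible for $\Theta^k$, Lemma \ref{lem:tail} now gives
\[
\PP\{\|BX\|^2>9c_0^2\rho_k^2s\}\le e^{-s(k+1)},\qquad s\ge1 .
\]
With $b_k^2=27c_0^2\rho_k^2$, integration over $s\ge3$ yields
\[
\E(\|BX\|^2-b_k^2)_+\lesssim4^ke^{-3k}\psi_*^2\le2^{-k}\psi_*^2 .
\]
Apply Proposition \ref{prop:dual} on $\Theta^k$ with $\phi(\theta)=(\|B\theta\|^2-b_k^2)_+$. We obtain estimators $T_k$ for which $\xi_k=(\|T_k-B\theta\|-2b_k)_+$ satisfies
\begin{equation}\label{eq:excess}
\E_\theta\,\xi_k^2\lesssim2^{-k}\psi_*^2,\qquad\theta\in\Theta^k .
\end{equation}

We select among them by the rule of \citet{GL11}. Let $\widehat k$ minimize
\[
U_k=4b_k+\max_{l\ge k}\big(\|T_k-T_l\|-4b_l\big)_+ .
\]
For all $k,l$ we have $\|T_k-T_l\|\le U_k+U_l$, and so $\|T_{\widehat k}-T_k\|\le2U_k$. Also $U_k\le4b_k+2\max_{l\ge k}\xi_l$. Consequently
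\[
\|T_{\widehat k}-B\theta\|\le10\,b_k+5\max_{l\ge k}\xi_l .
\]
Given $\theta\in\Theta_\gamma$, take the first $k$ with $\rho_k\ge\psi_\gamma$. Then $\theta\in\Theta^l$ for all $l\ge k$. By (\ref{eq:excess}) the risk is $\lesssim\rho_k^2\le4\psi_\gamma^2$, which is the upper bound in Theorem \ref{thm:adapt}.

\section{Lower bound on the risk}\label{sec:lower}

We start from a nearly optimal $X$ in (\ref{eq:Omega}) and convert it into a prior of the same size whose posterior mean is small. From now on, constants may depend on the quantities named in Theorem \ref{thm:main}.

\textbf{Decoupling.} \
Let $\PP$ be a probability with full support on a finite set $S$. A \emph{filtration} is a sequence of successively finer partitions $\cP_0=\{S\},\cP_1,\dots,\cP_J$, the last being the partition into points. Draw $\zeta$ from $\PP$, and let $\cP_j(\zeta)$ be its cell in $\cP_j$. Given $\zeta$, draw cells $A_j\in\cP_j$, $1\le j\le J$, independently, with probabilities $\PP(A_j\mid\cP_{j-1}(\zeta))$. For a vector valued function $f$ on $S$, define
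\[
d_jf=f_{A_j}-f_{\cP_{j-1}(\zeta)},\qquad Df=\sum_{j=1}^Jd_jf .
\]
With $\cP_j(\zeta)$ in place of $A_j$, this would be the martingale decomposition of $f(\zeta)-\E f$. Each $d_jf$ has the law of the martingale difference that it replaces. Given $\zeta$, the $d_jf$ are independent and centered.

If $f$ takes values in a UMD space and $1<s<\infty$, then
\begin{equation}\label{eq:decouple}
u_s^{-s}\,\E\|f-\E f\|^s\le\E\|Df\|^s\le u_s^s\,\E\|f-\E f\|^s ,
\end{equation}
where $u_s$ is the UMD constant of that space for $s$-th moments \citep{McConnell89}. The short proof is recalled in SM.

Now let $W:S\to\cH$ be $1$-subgaussian, and let $Z$ be an independent white noise. For $\eta>0$ put
\[
Y_\eta=\eta\,DW+Z,\qquad Q_\eta f=\E[Df\mid\zeta,Y_\eta].
\]
Only a finite dimensional projection of $Y_\eta$ is informative. Both $Df$ and $Q_\eta f$ are linear combinations of the values of $f$, with real random coefficients that do not depend on $f$. In particular $D$ and $Q_\eta$ commute with linear maps.

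\textbf{A prior with small posterior mean.}

\begin{lemma}\label{lem:key}
For every function $h$ from $S$ into a Hilbert space there is a filtration such that, for all $\eta>0$,
\[
\E|Q_\eta h|^2\le14\sqrt\kappa\ \eta\ \E|h|^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the levels.} Let $\lambda_j=4^{-j}\lambda_0$, with $\lambda_0$ so large that $\cP_0=\{S\}$ maximizes $\Psi_{\lambda_0}$. Let $\cP_j$ maximize $\Psi_{\lambda_j}$ among the refinements of $\cP_{j-1}$. There are finitely many partitions and $\lambda_j\to0$, so $\E[h\mid\cP_{J-1}]=h$ for some $J$. Stop there and let $\cP_J$ be the partition into points. Then $d_Jh=0$, and below $i$ and $j$ range over $1,\dots,J-1$.

Put $v_j=\E|d_jh|^2$ and $H_j=H(\cP_j)$. Orthogonality of martingale differences gives $\sum_jv_j\le\E|h|^2$. Comparing $\cP_j$ with $\cP_{j-1}$ gives $\lambda_j(H_j-H_{j-1})\le v_j$. Hence
\begin{equation}\label{eq:budget}
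\sum_j\lambda_jH_j\le\sum_j\sum_{i\le j}4^{i-j}v_i\le\tfrac43\,\E|h|^2 .
\end{equation}
By Lemma \ref{lem:partition} and Jensen's inequality,
\begin{equation}\label{eq:condsub}
\text{given $\zeta$, the vector $d_jh$ is $\sqrt{4\kappa\lambda_j}$-subgaussian.}
\end{equation}

\emph{Step 2: the information about level $i$.} Given $\zeta$, the cells are independent. So revealing $A_{i+1},\dots,A_J$ can only increase the information about $A_1,\dots,A_i$. Together with the Gaussian channel bound $I(U;U+Z)\le\frac12\E|U|^2$, this gives
\begin{equation}\label{eq:info}
\begin{split}
I(A_i;Y_\eta\mid\zeta)&\le I(A_1,\dots,A_i;Y_\eta\mid\zeta,A_{i+1},\dots,A_J)\\
&\le\frac{\eta^2}2\sum_{l\le i}\E|d_lW|^2
=\frac{\eta^2}2\,\E\big|\E[W\mid\cP_i]\big|^2\le\eta^2H_i .
\end{split}
\end{equation}
The last step is the first bound in (\ref{eq:transport}).

\emph{Step 3: almost orthogonality.} Let $g_j=\E[d_jh\mid\zeta,Y_\eta]$, so that $Q_\eta h=\sum_jg_j$. Fix $i\le j$. Draw $A_i^*$ from the conditional law of $A_i$ given $(\zeta,Y_\eta)$, conditionally independently of $A_1,\dots,A_J$. Let $d_i^*h$ be $d_ih$ with $A_i^*$ in place of $A_i$. Then $\E|d_i^*h|^2=v_i$ and
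\[
\E\langle g_i,g_j\rangle=\E\langle d_i^*h,d_jh\rangle=\E\big\langle d_i^*h,\ \E[d_jh\mid\zeta,A_i^*]\big\rangle .
\]
Given $\zeta$, the sequence $A_j\to Y_\eta\to A_i^*$ is a Markov chain, and $(A_i^*,Y_\eta)$ has the law of $(A_i,Y_\eta)$. By data processing and (\ref{eq:info}), $I(A_j;A_i^*\mid\zeta)\le\eta^2H_i$. So (\ref{eq:condsub}) and the second bound in (\ref{eq:transport}), applied given $\zeta$, yield
\[
\E\big|\E[d_jh\mid\zeta,A_i^*]\big|^2\le8\kappa\lambda_j\eta^2H_i=8\kappa\eta^2\,4^{i-j}\lambda_iH_i .
\]
By the Cauchy--Schwarz inequality,
\[
|\E\langle g_i,g_j\rangle|\le\sqrt{8\kappa}\ \eta\ 2^{i-j}\sqrt{v_i\,\lambda_iH_i}.
\]
Summing first over $j\ge i$ and then using (\ref{eq:budget}), we get
\[
\E|Q_\eta h|^2\le4\sqrt{8\kappa}\ \eta\sum_i\sqrt{v_i\,\lambda_iH_i}\le4\sqrt{32\kappa/3}\ \eta\ \E|h|^2 .\qedhere
\]
\end{proof}

The function $h$ need not be linearly related to $W$. This freedom allows us to pass from Hilbert loss to other norms.

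\textbf{Other loss functions.} \
Assume that $\Omega>0$. By (\ref{eq:finite}) and symmetrization, there is a symmetric feasible $X$ with finitely many values and $\E\|BX\|^2\ge\Omega^2/2$. Lemma \ref{lem:tail} and H\"older's inequality give
\begin{equation}\label{eq:moments}
\E\|BX\|^4\lesssim\Omega^4,\qquad\E\|BX\|\gtrsim\Omega .
\end{equation}
Let $S$ be the support of $X$ and $\PP$ its law. Put $W=KX/\epsilon$ and $f=BX$.

\begin{lemma}\label{lem:loss}
There are constants $s>1$ and $c_1,c_2,\eta_0>0$, and a filtration, such that
\[
\E\|Df\|\ge c_1\Omega,\qquad(\E\|Df\|^s)^{1/s}\le c_2\Omega,\qquad\E\|Q_\eta f\|\le\tfrac12c_1\Omega\quad\text{for }\eta\le\eta_0 .
\]
\end{lemma}

\begin{proof}
We treat (L1) here and (L2) in SM. By interpolation, $F$ is UMD with $u(F)\le u(F_1)$. For any filtration, (\ref{eq:decouple}) and (\ref{eq:moments}) give $\E\|Df\|^2\asymp\Omega^2$ and $\E\|Df\|^4\lesssim\Omega^4$. The first two claims follow, with $s=2$.

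Let $\mathfrak F$ be the usual class of analytic functions on the strip $0\le\operatorname{Re}z\le1$ that defines $[F_0,F_1]_\tau$. There are probability measures $\mu_0,\mu_1$ on $\R$ such that every $a\in\mathfrak F$ satisfies
\begin{equation}\label{eq:calderon}
\|a(\tau)\|\le\Big(\int\|a(\mathrm it)\|_{F_0}\,d\mu_0\Big)^{1-\tau}\Big(\int\|a(1+\mathrm it)\|_{F_1}\,d\mu_1\Big)^{\tau}
\end{equation}
\citep[Lemma 4.3.2]{BL76}. For each $x\in S$ choose $a_x\in\mathfrak F$ with $a_x(\tau)=f(x)$ and with boundary norms at most $2\|f(x)\|$. Define
\[
h(x)=\big(a_x(\mathrm it)\big)_t\in L_2(\mu_0;F_0),\qquad k(x)=\big(a_x(1+\mathrm it)\big)_t\in L_2(\mu_1;F_1).
\]
The first space is a Hilbert space, and the second has UMD constant $u(F_1)$. Take the filtration that Lemma \ref{lem:key} provides for $h$. Then $\E|Q_\eta h|^2\lesssim\eta\,\Omega^2$. Jensen's inequality and (\ref{eq:decouple}) give $\E\|Q_\eta k\|^2\lesssim\Omega^2$.

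Combine the functions $a_x$ with the coefficients of $Q_\eta$, and apply (\ref{eq:calderon}) to the result. This gives $\|Q_\eta f\|\le|Q_\eta h|^{1-\tau}\|Q_\eta k\|^\tau$. By H\"older's inequality $\E\|Q_\eta f\|\lesssim\eta^{(1-\tau)/2}\Omega$, which proves the third claim.
\end{proof}

\textbf{Lower bound in Theorem \ref{thm:main}.} \
Use the filtration of Lemma \ref{lem:loss} and the prior $\theta=\eta\,DX$, with $\eta\le\eta_0$. The data are then $Y=K\theta+\epsilon Z=\epsilon Y_\eta$. Let $\theta^*$ be a conditionally independent copy of $\theta$ given $(\zeta,Y)$. By Jensen's inequality,
\[
\E\|B\theta-B\theta^*\|\ge\eta\,\E\|Df-Q_\eta f\|\ge\tfrac12c_1\eta\,\Omega .
\]
Let $G$ be the event that both $\theta$ and $\theta^*$ lie in $\Theta$. Since $X$ is centered and $\|X\|_E\le1$, (\ref{eq:decouple}) gives $\E\|\theta\|_E^2\le\eta^2u(E)^2$. Thus $\PP(G^c)\le2\eta^2u(E)^2$, and
\[
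\E\big[\|B\theta-B\theta^*\|;G^c\big]\le2c_2\eta\,\Omega\,\big(2\eta^2u(E)^2\big)^{1-1/s}.
\]
Fix a constant $\eta\le\eta_0$ for which the right side is at most $\frac14c_1\eta\,\Omega$. The pairs $(\theta,Y)$ and $(\theta^*,Y)$ have the same law. So, for any estimator $T$,
\[
\tfrac14c_1\eta\,\Omega\le\E\big[\|B\theta-B\theta^*\|;G\big]\le2\,\E\big[\|T-B\theta\|;\theta\in\Theta\big]\le2\sup_{\theta\in\Theta}\E_\theta\|T-B\theta\| .
\]
Hence $R_N\ge(c_1\eta/8)^2\Omega^2$, and Theorem \ref{thm:main} is proved.

\textbf{The adaptive lower bound.} \
By scaling, suppose that $T$ has risk at most $\psi_\gamma^2$ on each $\Theta_\gamma$. Theorem \ref{thm:main} gives $\Omega(\Theta_\gamma,\epsilon)\lesssim\psi_\gamma$. For the second term we follow \citet{BL96}. Let $\theta\in\Theta_\gamma$ satisfy $|K\theta|\le\epsilon_\gamma$. The likelihood ratio of $\theta$ to $0$ has second moment $e^{|K\theta|^2/\epsilon^2}\le e\psi_\gamma/\psi_*$. Also $\E_0\|T\|^2\le\psi_*^2$, because $0$ lies in the smallest class. By the Cauchy--Schwarz inequality, $\E_\theta\|T\|\le\sqrt{e\psi_*\psi_\gamma}$. Therefore
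\[
\|B\theta\|\le\E_\theta\|T-B\theta\|+\E_\theta\|T\|\le(1+\sqrt e)\,\psi_\gamma .
\]
This bounds $\omega(\Theta_\gamma,\epsilon_\gamma)$ and completes the proof of Theorem \ref{thm:adapt}.

\newpage
\setcounter{equation}{0}\renewcommand{\theequation}{S\arabic{equation}}

\section*{Supplementary Material}

\subsection*{Proof of equation (\ref{eq:decouple})}

Let $\mathcal G_j$ be generated by $\cP_j(\zeta),A_1,\dots,A_j$, and put $m_j=f_{\cP_j(\zeta)}-f_{\cP_{j-1}(\zeta)}$. Given $\mathcal G_{j-1}$, the cells $\cP_j(\zeta)$ and $A_j$ are independent and identically distributed. Reveal first the unordered pair and then its order. This shows that
\[
\tfrac12(m_1+d_1f),\quad\tfrac12(m_1-d_1f),\quad\tfrac12(m_2+d_2f),\quad\tfrac12(m_2-d_2f),\quad\dots
\]
is a martingale difference sequence. Its sum is $f(\zeta)-\E f$, and its alternating sum is $Df$. The UMD inequality gives both bounds.

\subsection*{Proof of Lemma \ref{lem:loss} for $L_1$ loss}

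We gain integrability by a change of density, in the manner of \citet{Rosenthal73}. Put
\[
\varphi(t)=\E|f(t)|,\qquad m=\int\varphi\,d\nu,\qquad\tilde\nu=\varphi\nu/m,\qquad a=f/\varphi\quad\text{on }\{\varphi>0\}.
\]
By (\ref{eq:moments}), $m\asymp\Omega$. Write $\|\cdot\|_s$ for the $L_s$ norm with respect to the product of the underlying probability and $\tilde\nu$. Then $\|a\|_1=1$, and
\begin{equation}\label{eq:density}
\E\|Df\|=m\|Da\|_1,\quad(\E\|Df\|^s)^{1/s}\le m\|Da\|_s,\quad\E\|Q_\eta f\|=m\|Q_\eta a\|_1 .
\end{equation}

A UMD space has Rademacher type $p_0$ for some $p_0\in(1,2]$ \citep[Chapter 7]{HNVW}. Both $p_0$ and the type constant can be taken to depend only on $u(E)$. Indeed, otherwise an $\ell_2$-sum of spaces with bounded UMD constants would be a UMD space with no such type.

Let $X_1,\dots,X_n$ be independent copies of $X$, with corresponding $a_1,\dots,a_n$, and let $V=n^{-1/p_0}\sum_iX_i$. Then $\E\|V\|_E^2\lesssim1$, and $KV$ is symmetric and $\epsilon$-subgaussian. For a symmetric vector the subgaussian condition is a bound on $\E\cosh\langle v,KV\rangle$, so $V/\max(1,\|V\|_E)$ is feasible. The Cauchy--Schwarz inequality gives $\E\|BV\|\lesssim\Omega$. By symmetry,
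\[
\big\|\max_i|a_i|\big\|_1\le\Big\|\sum_ia_i\Big\|_1\lesssim n^{1/p_0}.
\]
For each $t$ we have $\PP\{|a(t)|>2n\}\le1/(2n)$. Considering the events on which exactly one $|a_i(t)|$ exceeds $2n$, we find
\[
\E\max_i|a_i(t)|\ge\frac n2\,\E\big[|a(t)|;\,|a(t)|>2n\big].
\]
Hence $\|a\mathbf 1\{|a|>x\}\|_1\lesssim x^{-(1-1/p_0)}$ for $x\ge1$. With $s=1+\frac12(1-1/p_0)$,
\[
\|a\|_s^s=(s-1)\int_0^\infty x^{s-2}\,\|a\mathbf 1\{|a|>x\}\|_1\,dx\lesssim1 .
\]

Put $s'=(1+s)/2$ and apply the scalar case of (\ref{eq:decouple}) for each $t$. For any filtration, this gives $\|Da\|_s\lesssim1$ and $\|Da\|_{s'}\gtrsim\|a\|_{s'}\ge1$. H\"older's inequality then gives $\|Da\|_1\gtrsim1$. By (\ref{eq:density}), the first two claims hold.

Finally, use the filtration of Lemma \ref{lem:key} for $h=a\mathbf 1\{|a|\le x\}$, regarded as a function from $S$ into $L_2(\tilde\nu)$. Then
\[
\|Q_\eta a\|_1\le\|Q_\eta h\|_2+\|D(a-h)\|_{s'}\lesssim x\sqrt\eta+x^{1-s/s'} .
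\]
Choosing first $x$ large and then $\eta_0$ small proves the third claim.

\subsection*{Proof of Theorem \ref{thm:sharp}}

Sufficiency follows from Theorem \ref{thm:main}. For necessity we construct two families of problems with $\epsilon=1$, $\Omega\gtrsim1$ and $R_N\lesssim1/M$, where the integer $M\ge2$ is arbitrary and the constants are absolute. Both use the fact that a vector of high dimension can be detected well below the level at which it can be estimated \citep{IS03}.

\textbf{The tree.} \
Put $n_1=M^3$, $N_j=2^{n_1+\dots+n_j}$ and $n_{j+1}=6M^7N_j$. The $N_j$ nodes at depth $j$ are the sequences $w=(s_1,\dots,s_j)$ with $s_i\in\{\pm1\}^{n_i}$. Nodes at depth $M$ are \emph{leaves}, and those at depths $1,\dots,M-1$ are \emph{inner}. For an inner node $w$ at depth $j$, write $n(w)=n_{j+1}$ and denote its children by $ws$.

In both examples the data include, for each inner $w$, a block $y_w=b(w)+z_w\in\R^{n(w)}$ with $|b(w)|^2\le Mn(w)$. With $n=n(w)$, call $w$
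\[
\text{\emph{weak} if }|b(w)|^2\le\frac n{M^2},\quad
\text{\emph{strong} if }|b(w)|^2\ge\frac{4n}{M^2},\quad
\text{\emph{flagged} if }|y_w|^2\ge n+\frac{2n}{M^2}.
\]
An \emph{error} is a flagged weak node or an unflagged strong node. The variable $|y_w|^2$ has mean $n+|b(w)|^2$ and variance $2n+4|b(w)|^2\le6Mn$. By Chebyshev's inequality, an error at $w$ has probability at most $6M^5/n$. In both examples at most $M^3$ nodes will fail to be weak. Therefore
\begin{equation}\label{eq:flags}
\E\,\#\{\text{errors}\}\le1/M,\qquad\E\,\#\{\text{flagged nodes}\}\le2n_1 .
\end{equation}

Let $\ell=(s_1,\dots,s_M)$ be a uniformly random leaf. Let $b_\ell$ have block $s_{j+1}$ at the ancestor of $\ell$ at depth $j$, for $1\le j<M$, and zero blocks elsewhere. Then $b_\ell$ is $1$-subgaussian. Indeed, successive conditioning gives $\E\exp(\langle v,b_\ell\rangle-\frac12\sum_w|v_w|^2)\le1$, where the sum is over the inner ancestors of $\ell$ and is at most $|v|^2$.

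\textbf{The case $(p,r)=(1,2)$.} \
Index $\theta$ by the leaves, with $\|\theta\|_1\le1$. Let $\mu(w)$ and $m(w)$ be the sums of $\theta_\ell$ and of $|\theta_\ell|$ over the leaves at or below $w$. Let $B\theta=(M^{-1/2}\mu(w))_w$, over all nodes at depths $1,\dots,M$. Let $K\theta$ consist of the blocks $b(w)=\sum_s\mu(ws)\,s$, together with one scalar $\sqrt{n_j}\,\mu(w)$ for each $w$ at each depth $j\ge1$. Since $|b(w)|\le m(w)\sqrt{n(w)}$, at most $M$ nodes at each depth are not weak.

Take $X=\pm e_\ell$ with an independent random sign, so that $\|BX\|=1$. The block part of $KX$ is $\pm b_\ell$. For $k\ge2$, the inner product of its scalar part with a unit vector has $L_k$ norm at most
\[
\sum_j\sqrt{n_j}\,2^{-n_j/k}\lesssim\sqrt k ,
\]
because $N_j\ge2^{n_j}$ and $n_{j+1}\ge2n_j$. So $KX$ is $O(1)$-subgaussian, and $\Omega\gtrsim1$.

Estimate $\mu(w)$ by its rescaled scalar observation if $w$ is flagged, and by $0$ otherwise. The flags are independent of the scalar observations. By (\ref{eq:flags}), the flagged nodes contribute at most $2$ to $\sum_w\E(\widehat\mu(w)-\mu(w))^2$. The unflagged strong nodes contribute at most $1$, and so do the leaves.

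It remains to bound $\sum\mu(w)^2$ over the inner nodes that are not strong. For such a node, let $w'$ be a child with the largest $m(w')$, and put $\delta=m(w)-m(w')$. The definition of $b(w)$ gives $|\mu(w')|\le2/M+\delta$. Hence $|\mu(w)|\le2/M+2\delta$. Since $\sum_sm(ws)^2\le m(w)m(w')$, it follows that
\[
\mu(w)^2\le m(w)\Big(\frac2M+2\delta\Big)\le\frac{2m(w)}M+2\Big(m(w)^2-\sum_sm(ws)^2\Big).
\]
The right side is nonnegative at every inner node. Its sum over all inner nodes is at most $4$, because the second term telescopes. Altogether $R_N\le8/M$.

\textbf{The case $(p,r)=(2,\infty)$.} \
Now $\theta=(\theta_w)$ has one block $\theta_w\in\R^{n(w)}$ for each inner node, with $|\theta|\le1$. Let $K\theta$ consist of the blocks $b(w)=\sqrt{Mn(w)}\,\theta_w$. At most $M^3$ nodes are not weak. Index $B\theta$ by the leaves, with
\begin{equation}\label{eq:path}
(B\theta)_\ell=\frac1M\sum_{j=1}^{M-1}\frac{\langle b(s_1,\dots,s_j),\,s_{j+1}\rangle}{n_{j+1}},\qquad\ell=(s_1,\dots,s_M).
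\end{equation}
The vector $X$ defined by $KX=b_\ell$ is feasible, and $\|BX\|_\infty\ge1/2$.

To estimate $(B\theta)_\ell$, let $w$ be the deepest flagged ancestor of $\ell$. Keep the terms of (\ref{eq:path}) strictly above $w$, and replace each block $b$ by its observation. If no ancestor is flagged, use $0$.

The noise in this estimate depends on $\ell$ only through $w$. For fixed $w$ it has variance at most $1/(Mn_1)$ and is independent of the flag at $w$. By (\ref{eq:flags}), its largest square over flagged $w$ has mean at most $2/M$.

The term of (\ref{eq:path}) at a node $w'$ is at most $M^{-1/2}|\theta_{w'}|$ in absolute value, so the omitted terms always total at most $1$. If there are no errors, the term at $w$ is at most $M^{-1/2}$, and every other omitted term is at most $2/M^2$. Errors occur with probability at most $1/M$. Hence $R_N\lesssim1/M$.

\textbf{The remaining cases.} \
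We claim that an example for finite dimensional spaces $(E',F')$ transfers to $(\ell_p^n,\ell_r^m)$ whenever $E'$ and $F'$ embed in these spaces with distortion at most $2$, at the cost of an absolute factor in $R_N/\Omega^2$. For the loss, compose $B$ with the embedding.

For the class, identify $E'$ with a subspace $L\subset\ell_p^n$ so that its unit ball $\Theta'$ satisfies $\Theta'\subset\Theta\cap L\subset2\Theta'$. Let $\Pi$ be any linear projection onto $L$. Use the operators $B\Pi$ and
\[
\theta\mapsto\big(K\Pi\theta,\ \Lambda(\theta-\Pi\theta)\big),
\]
with $\Lambda$ large. Feasible vectors remain feasible, so $\Omega$ does not decrease. Fit $\theta_0\in\Theta$ to the second block of data by least squares. As $\Lambda\to\infty$, $(I-\Pi)(\theta-\theta_0)$ tends to $0$ in probability, uniformly in $\theta\in\Theta$. So $\Pi(\theta-\theta_0)\in6\Theta'$ with probability tending uniformly to one.

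Subtracting $K\Pi\theta_0$ from the first block gives an observation of $\Pi(\theta-\theta_0)$ in the original model, with noise independent of $\theta_0$. Apply a bounded estimator whose risk on $6\Theta'$ is at most a constant times $R_N(6\Theta',1)\le36R_N(\Theta',1)$, and add back $B\Pi\theta_0$. For large $\Lambda$ the resulting risk is $\lesssim R_N(\Theta',1)$, which proves the claim.

By Dvoretzky's theorem, every Euclidean space embeds with distortion at most $2$ in $\ell_p^n$ for $n$ large, whatever $p\in[1,\infty]$. Also $\ell_1^k$ embeds isometrically in $\ell_\infty^{2^k}$. The first example therefore gives $c(1,r)=c(\infty,r)=0$ for all $r$, and the second gives $c(p,\infty)=0$ for all $p$.

\end{document}
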